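\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\Gamma}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\oX}{\overline{X}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ab}{ab}

\begin{document}

\title[Quasi-K\"ahler groups and cube complexes]{Quasi-K\"ahler groups,
cube complexes, and Artin groups}
\author{Claude}
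\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a factorization theorem for actions of quasi-projective groups,
and more generally of quasi-K\"ahler groups, on finite-dimensional CAT(0)
cube complexes. It follows that such a group virtually embeds in a
right-angled Artin group if and only if it virtually embeds in a product
of free groups and surface groups. It also follows that the braid groups
on four or more strands do not act properly on any finite-dimensional
CAT(0) cube complex, and so are not virtually special. Finally, we
determine all quasi-projective Artin groups.
\end{abstract}
\maketitle

\section{Introduction}
\label{sect:intro}

\subsection{Two classes of groups}
The {\em right-angled Artin group} $G_\G$ of a finite simple graph $\G$
is generated by the vertices of $\G$, subject to the condition that
adjacent vertices commute. It acts freely on a finite-dimensional CAT(0)
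cube complex. A group is {\em quasi-K\"ahler} if it is the fundamental
group of $\oX\setminus D$, where $\oX$ is a compact, connected K\"ahler
manifold and $D$ is a possibly empty divisor with simple normal crossings.
The main examples are the {\em quasi-projective} groups, that is, the
fundamental groups of smooth complex quasi-projective varieties. Among
these are the arrangement groups and the braid groups.

Papadima and Suciu \cite[Theorem 5.5 and Remark 5.7]{PS} computed the
first resonance variety of $G_\G$. They observed that its components
usually overlap, which never happens for an arrangement group. Building
on this, Dimca, Papadima, and Suciu \cite{DPS} proved that $G_\G$ is
quasi-K\"ahler only when it is a product of free groups.

This leaves two larger questions. Much of the importance of right-angled
Artin groups comes from their subgroups \cite{HW1}. Which quasi-K\"ahler
groups occur among those subgroups, up to finite index, or at least act
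properly on a cube complex? And which Artin groups, not necessarily
right-angled, are quasi-K\"ahler? We answer the first question for
finite-dimensional complexes, and the second one in full.

\subsection{Cubical actions and pencils}
\label{subsec:intro main}
By a {\em curve group} we mean the fundamental group of a smooth algebraic
curve: a finitely generated free group, or the group of a closed
orientable surface. A {\em pencil} on a group is an epimorphism onto a
curve group, with finitely generated kernel.

Let a quasi-K\"ahler group $G$ act on a finite-dimensional CAT(0) cube
complex $Y$. In Theorem~\ref{thm:main}, we find a finite-index subgroup
$G_0$ and pencils $f_i\colon G_0\to\Lambda_i$ such that {\em every element
in the kernel of
\begin{equation}
\label{eq:Phi}
\Phi=(\ab,f_1,\dots,f_r)\colon G_0\longrightarrow
\Z^{b}\times\Lambda_1\times\cdots\times\Lambda_r
\end{equation}
fixes a point of $Y$}. Here $\ab$ is the projection onto
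$H_1(G_0)/\text{torsion}$. Nothing is assumed about the action, and $Y$
need not be locally finite.

Call an action {\em proper} if its point stabilizers are finite. For a
virtually torsion-free quasi-K\"ahler group, we deduce in
Theorem~\ref{thm:equiv} that three conditions are equivalent: acting
properly on a finite-dimensional CAT(0) cube complex, virtually embedding
in some $G_\G$, and virtually embedding in a product of curve groups.

For {\em compact} K\"ahler manifolds, results of this kind go back to
Gromov and Schoen \cite{GS}, who treated trees, and to Delzant and Gromov
\cite{DG}. Py \cite{Py} factored homomorphisms to Coxeter groups and to
right-angled Artin groups. The work closest to ours is that of Delzant and
Py \cite{DP}. They classified the K\"ahler groups that act properly and
cocompactly on a CAT(0) cube complex, by means of a factorization theorem
for locally finite complexes. In the open case, Corlette and Simpson
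\cite{CoS} treated the actions on trees that come from rank two local
systems with quasi-unipotent monodromy at infinity.

\subsection{Braid groups}
A finitely generated group is {\em virtually special}, in the sense of
Haglund and Wise and with no compactness required, exactly when it
virtually embeds in some $G_\G$. Haglund and Wise \cite{HW2} proved that
Coxeter groups are virtually special, and raised the same question for
Artin groups; see also \cite{Wi}. The braid groups $B_n$ are the basic
test case. Huang, Jankiewicz, and Przytycki \cite{HJP} and Haettel
\cite{Ha} ruled out proper {\em cocompact} cubical actions for many Artin
groups, including $B_n$ for $n\ge4$. Their results do not decide the
question, since a subgroup of $G_\G$ need not admit a proper cocompact
action.

In Theorem~\ref{thm:braid}, we show that {\em for $n\ge4$, no
finite-index subgroup of $B_n$ acts properly on a finite-dimensional
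CAT(0) cube complex}. In particular, $B_n$ is not virtually special. The
same holds for every irreducible Artin group of spherical or affine type
and of rank at least $3$. Actions on infinite-dimensional complexes are
beyond the reach of our method.

\subsection{Serre's problem for Artin groups}
Serre asked which groups are quasi-projective. Kapovich and Millson
\cite{KM} constructed Artin groups that are not. The right-angled case was
settled in \cite{DPS}, and the case of even labels by Blasco-Garc\'{\i}a
and Cogolludo-Agust\'{\i}n \cite{BC}. In Theorem~\ref{thm:serre}, we prove
that {\em an Artin group is quasi-projective if and only if each of its
irreducible factors is spherical, affine, or free}. No other Artin group
has a quasi-K\"ahler subgroup of finite index.

\subsection{Harmonic functions and resonance}
Resonance in $G_\G$ arises because disjoint hyperplanes give cohomology
classes with zero cup product. Our proof rests on an analytic counterpart
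of this fact. As in \cite{DG} and \cite{DP}, we attach to a half-space $h$
of $Y$ a bounded pluriharmonic function $u_h$ on the universal cover of
$\oX\setminus D$. In Proposition~\ref{prop:isotropy}, we show that
\begin{equation}
\label{eq:intro iso}
\partial u_h\wedge\partial u_k=0\quad\text{whenever } h\cap k=\emptyset .
\end{equation}
The power sums of the forms $\partial u_h$ then produce a map to a curve.

The difficulty in the open case is that a loop around $D$ may act on $Y$
without fixed points. The functions $u_h$ may then have infinite energy,
and their level sets need not be compact modulo the stabilizer of $h$. Two
observations deal with this. First, the Hilbert distance between vertices
of $Y$ is the square root of their combinatorial distance, and this makes
the energy grow at most linearly. Second, \eqref{eq:intro iso} can be
derived from a Liouville argument along the leaves of $\partial u_h$,
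which needs only this growth rate and the finite dimension of $Y$.

\section{Half-spaces and characters}
\label{sect:cubes}

\subsection{Cube complexes}
Throughout, $Y$ is a CAT(0) cube complex of finite dimension $\delta$,
with a base vertex $p$, and $G$ is a finitely generated group acting on
$Y$ by cubical automorphisms. Each hyperplane splits the vertex set into
two nonempty {\em half-spaces}, $h$ and $h^*$. Two half-spaces $h$ and $k$
{\em cross} if each of $h,h^*$ meets each of $k,k^*$. An element $g$
{\em skewers} $h$ if $g^mh\subsetneq h$ for some $m\in\Z$; it then skewers
$h^*$ as well. An element is {\em elliptic} if it fixes a point of $Y$, or
equivalently, if it has bounded orbits.

We use the following standard facts; see \cite{Sa} and \cite[\S2]{CaS}.
\begin{enumerate}
\item[(C1)] The number of hyperplanes separating two vertices $q,q'$ is
their distance $\dist(q,q')$ in the $1$-skeleton.
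\item[(C2)] A family of pairwise crossing half-spaces has at most $\delta$
members.
\item[(C3)] An element that is not elliptic skewers some half-space.
\end{enumerate}

By (C1), a strictly decreasing sequence of half-spaces has empty
intersection. Hence, if $ah\subsetneq h$, then
\begin{equation}
\label{eq:skewer}
a^jp\in h\ \text{ for } j\gg0,\qquad a^jp\notin h\ \text{ for } j\ll0 .
\end{equation}
In particular, some translate of $h$ separates $p$ from $gp$, with $g$ in
a fixed finite generating set. Thus, {\em the skewered half-spaces fall
into finitely many $G$-orbits}.

\subsection{Narrow half-spaces}
Call a half-space $h$ {\em narrow} if there is a bound on the size of the
families of pairwise disjoint $G$-translates of $h$. Narrow half-spaces
account for the factor $\Z^b$ in \eqref{eq:Phi}. The next proof is in the
spirit of Caprace's appendix to \cite{CFI}.

\begin{lemma}
\label{lem:narrow}
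If $h$ is narrow, then $G$ has a finite-index subgroup $G_0$ such that no
element of the commutator subgroup $G_0'$ skewers a $G$-translate of $h$.
\end{lemma}

\begin{proof}
A {\em chain} is a strictly decreasing sequence $c=(c_i)_{i\ge1}$ in the
orbit $Gh$. Let $U(c)$ be the set of those $k\in Gh$ that contain some
$c_i$. We first show that there are only finitely many sets $U(c)$.

Suppose $U(c)\not\subset U(c')$, so that some $c_{i_0}$ contains no term
of $c'$. If $c_i\cap c'_j=\emptyset$ for some $i$ and $j$, call the two
chains disjoint. Otherwise, for each $i\ge i_0$, both $c_i$ and $c_i^*$
meet every $c'_j$. Since $\bigcap_j c'_j=\emptyset$, it follows that $c_i$
crosses $c'_j$ for all large $j$. In this case, write $c\to c'$.

Now suppose there is an infinite sequence of chains with distinct sets
$U(c)$. By Ramsey's theorem, either infinitely many of them are pairwise
disjoint, or there are chains $c^0,\dots,c^\delta$ with $c^\alpha\to
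c^\beta$ for all $\alpha<\beta$. The first case contradicts narrowness. In
the second case, choose a term from each chain in turn, each time far
enough along. This gives $\delta+1$ pairwise crossing half-spaces,
contradicting (C2).

Let $G_0$ be the finite-index subgroup that preserves each set $U=U(c)$.
By (C1) and the invariance of $U$, the formula
\[
\chi_U(g)=\sum_{k\in U}\big(\one_k(gp)-\one_k(p)\big)
\]
defines a homomorphism $G_0\to\Z$. Suppose $g\in G_0$ skewers $k_0\in Gh$.
Let $a$ be a power of $g$ with $ak_0\subsetneq k_0$, and take $U=U(c)$ for
the chain $c_i=a^ik_0$. Split the sum $\chi_U(a)$ according to the
$\langle a\rangle$-orbits in $U$. A finite orbit contributes $0$. The
infinite orbit of a half-space $k$ contributes the telescoping sum
\[
\sum_{j\in\Z}\big(\one_k(a^{j+1}p)-\one_k(a^jp)\big)
=1-\lim_{j\to-\infty}\one_k(a^jp)\ge0,
\]
by \eqref{eq:skewer}. The orbit of $k_0$ contributes $1$. Hence
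$\chi_U(a)>0$, and so $g\notin G_0'$.
\end{proof}

\subsection{Admissible families}
Let $\OO$ be a nonempty, countable, $G$-invariant set of half-spaces,
closed under $k\mapsto k^*$. We say $\OO$ is {\em admissible} for $G$ if:
\begin{enumerate}
\item[(A1)] $\OO$ carries no $G$-invariant, finitely additive probability
measure;
\item[(A2)] each member of $\OO$ is skewered by some element of $G$;
\item[(A3)] any two members of $\OO$ are joined by a finite sequence in
$\OO$ in which consecutive terms do not cross.
\end{enumerate}
Condition (A1) means that the real Hilbert space $\ell^2(\OO)$ has no
almost invariant vectors. That is, for a finite generating set $S$ of $G$,
there is a constant $C$ with
\begin{equation}
\label{eq:gap}
\abs{\xi}\le C\max_{g\in S}\abs{g\xi-\xi},\quad\text{for all }
\xi\in\ell^2(\OO).
\end{equation}

\begin{lemma}
\label{lem:wide}
Suppose $h$ is skewered by an element of $G$, and neither $h$ nor $h^*$ is
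narrow. Then $Gh\cup Gh^*$ is a finite union of sets, each admissible for
a finite-index subgroup of $G$.
\end{lemma}

\begin{proof}
Suppose $\OO=Gh\cup Gh^*$ carries an invariant, finitely additive
probability measure $\mu$. For $k\in\OO$, let $I(k)$ be the set of
$l\in\OO$ with $l\subset k$ or $l^*\subset k$. If $k_1,\dots,k_N$ are
pairwise disjoint translates of $k$, and $N\ge3$, then the sets $I(k_i)$
are pairwise disjoint. As $N$ can be arbitrarily large, $\mu(I(k))=0$.
Every $l$ outside $I(k)\cup I(k^*)$ crosses $k$. We may therefore pick,
one at a time, any number of pairwise crossing half-spaces, contradicting
(C2). So $\OO$ satisfies (A1).

By (C2), the equivalence relation on $\OO$ generated by non-crossing has
at most $\delta$ classes. Each class is closed under $k\mapsto k^*$, and
satisfies (A3). Conditions (A1) and (A2) pass to finite-index subgroups
and to invariant subsets. Hence, each class is admissible for its
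stabilizer.
\end{proof}

\begin{lemma}
\label{lem:mult}
Let $h$ and $k$ be disjoint half-spaces, and let $H$ be the stabilizer of
$h$ in $G$. Then each vertex lies in at most $\delta$ members of the orbit
$Hk$.
\end{lemma}

\begin{proof}
For $k'\in Hk$, the number of half-spaces $l$ with $k'\subset l\subset
h^*$ is finite and independent of $k'$. So no member of $Hk$ properly
contains another. Moreover, all their complements contain $h$. Thus, two
distinct members with a common vertex must cross, and (C2) applies.
\end{proof}

\subsection{A convex set}
Fix an admissible family $\OO$. For a vertex $q$, put
$\iota(q)=(\one_k(q))_{k\in\OO}$. These points lie in the affine Hilbert
space $\iota(p)+\ell^2(\OO)$, on which $G$ acts isometrically by permuting
coordinates. By (C1),
\begin{equation}
\label{eq:sqrt}
\abs{\iota(q)-\iota(q')}^2\le2\dist(q,q').
\end{equation}
Let $\CC$ be the closed convex hull of the points $\iota(q)$. It is
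$G$-invariant, and every $\xi\in\CC$ satisfies
\begin{equation}
\label{eq:convex}
0\le\xi_k\le1,\qquad \xi_k+\xi_{k^*}=1,\qquad
\sum_{l\in Hk}\xi_l\le\delta,
\end{equation}
where in the last inequality $h,k\in\OO$ and $H$ are as in
Lemma~\ref{lem:mult}.

\section{Harmonic functions and energy growth}
\label{sect:harmonic}

\subsection{Poincar\'e metrics}
\label{subsec:metric}
From now until the end of \S\ref{subsec:integral}, we assume that
$G=\pi_1(X)$, with $X=\oX\setminus D$ as in the Introduction, and that
$\OO$ is admissible for $G$. After multiplying $X$ by $\CP^2$, we may
assume $n=\dim X\ge2$. Write $\wX$ for the universal cover. The letter $C$
denotes positive constants, which may change from line to line.

Each point of $\oX$ is the center of a polydisc
$U=\{\abs{z_j}<e^{-2\pi}\}$ such that the coordinates extend to a
neighborhood of the closure of $U$, in which $D=\{z_1\cdots z_r=0\}$ for
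some $r\ge 0$. We call $U$ a {\em chart}. For $j\le r$, write
$z_j=e^{2\pi iw_j}$ and $w_j=x_j+iy_j$, so that $y_j>1$. The manifold $X$
has a complete K\"ahler metric that is comparable, in each chart, to
\begin{equation}
\label{eq:metric}
\sum_{j\le r}\frac{\abs{dw_j}^2}{y_j^2}+\sum_{j>r}\abs{dz_j}^2;
\end{equation}
see \cite[\S3]{Zu}. Fix such a metric, with K\"ahler form $\kappa$, and a
finite cover of $\oX$ by charts $U_\alpha$.

Let $\sigma$ be a section of a Hermitian line bundle on $\oX$, with
divisor $D$ and $\abs{\sigma}<1$. Put
\[
t=1-\log\abs{\sigma},\qquad \rho=\log t.
\]
In each chart, $t$ is comparable to $1+\sum_{j\le r}y_j$. The function
$\rho\ge0$ is proper on $X$. From \eqref{eq:metric}, we find a constant
$L\ge1$ with
\begin{equation}
\label{eq:volume}
\abs{d\rho}\le L,\qquad \vol\{\rho\ge R\}\le Ce^{-R}.
\end{equation}

\subsection{A Poincar\'e inequality}
By a {\em section} we mean a $G$-equivariant map
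$s\colon\wX\to\ell^2(\OO)$, locally of Sobolev class $W^{1,2}$. The
functions $\abs{s}^2$ and $\abs{ds}^2=\sum_k\abs{ds_k}^2$ descend to $X$.
We write $\norm{\cdot}$ for the $L^2$-norm over $X$.

\begin{lemma}
\label{lem:poincare}
There is a constant $C_0\ge1$ such that $\norm{s}\le C_0\norm{ds}$, for
every section $s$ with compact support in $X$.
\end{lemma}

\begin{proof}
Hardy's inequality gives
\[
\int_1^\infty f^2\,\frac{dy}{y^2}\le
C\int_1^\infty (f')^2\,dy+C\int_1^2f^2\,dy .
\]
Apply this to $f=\abs{s}$ in each $U_\alpha$, successively in the
variables $y_1,\dots,y_r$. We obtain a compact set $K\subset X$,
independent of $s$, with
$\norm{s}^2\le C\norm{ds}^2+C\int_K\abs{s}^2$.

Pick a ball $B\subset\wX$. Pick also a connected, relatively compact
domain $Q\subset\wX$ with smooth boundary, whose image contains $K$, and
which contains $B$ and all $gB$ with $g\in S$. Let $\xi$ be the mean value
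of $s$ on $Q$. The usual Poincar\'e inequality, summed over the
coordinates, gives
\[
\int_Q\abs{s-\xi}^2\le C\int_Q\abs{ds}^2\le C\norm{ds}^2.
\]
By equivariance, $\int_{gB}\abs{s-g\xi}^2=\int_B\abs{s-\xi}^2$. Hence
$\abs{g\xi-\xi}\le C\norm{ds}$ for $g\in S$, and so
$\abs{\xi}\le C\norm{ds}$, by \eqref{eq:gap}. Therefore
$\int_K\abs{s}^2\le C\norm{ds}^2$.
\end{proof}

\subsection{Averaging in the cusps}
We now construct an equivariant map of small energy. At height $y$ in a
cusp, we average over roughly $y$ turns around the divisor.

\begin{lemma}
\label{lem:initial}
There is a smooth, $G$-equivariant map $v\colon\wX\to\CC$ with
$\abs{dv}^2\le Ct$. Consequently,
\begin{equation}
\label{eq:initial}
\norm{e^{-\epsilon\rho}dv}^2\le C/\epsilon,\quad\text{for }
0<\epsilon\le1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda\colon\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on
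$(-\infty,0]$ and to $1$ on $[1,\infty)$. For $y>1$, put
\[
b(x+iy)=\lambda\Big(\frac{x}{y}\Big)-\lambda\Big(\frac{x-1}{y}\Big).
\]
Then $b\ge0$, the support of $b$ lies in $\{0\le x\le y+1\}$, and
$\sum_{\nu\in\Z}b(w-\nu)=1$. Both $y\,\partial_xb$ and $y\,\partial_yb$
are $O(1/y)$. Thus $\sum_\nu\abs{db(w-\nu)}\le C$, in the metric
$\abs{dw}^2/y^2$.

Let $\widetilde U_\alpha$ be the universal cover of $U_\alpha\setminus D$.
A lift $\widetilde U_\alpha\to\wX$ determines a homomorphism $\Z^r\to G$,
written $\nu\mapsto\gamma^\nu$, and identifies the preimage of
$U_\alpha\setminus D$ in $\wX$ with $G\times_{\Z^r}\widetilde U_\alpha$.
The $\Z^r$-equivariant maps
\[
p_\alpha=\gamma^{(\lfloor x_1\rfloor,\dots,\lfloor x_r\rfloor)}p,\qquad
v_\alpha=\sum_{\nu\in\Z^r}\ \prod_{j\le r}b(w_j-\nu_j)\
\iota(\gamma^\nu p)
\]
therefore extend to $G$-equivariant maps on this preimage. The
coefficients in $v_\alpha$ are nonnegative and add up to $1$, and the
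norms of their differentials have bounded sum. The vertices that occur are
within distance $Ct$ of $p_\alpha$. By \eqref{eq:sqrt},
\begin{equation}
\label{eq:local}
\abs{v_\alpha-\iota(p_\alpha)}+\abs{dv_\alpha}\le C\sqrt t .
\end{equation}

Let $\{\psi_\alpha\}$ be a smooth partition of unity on $\oX$, subordinate
to $\{U_\alpha\}$. We claim that $\dist(p_\alpha,p_\beta)$ is bounded over
the common support of $\psi_\alpha$ and $\psi_\beta$. Indeed, the real
oriented blow-up of $\oX$ along the components of $D$ is a compact
manifold with corners, with interior $X$, to which the functions
$\arg z_j$ extend continuously. The formula for $p_\alpha$ makes sense on
the part of its universal cover lying over $U_\alpha$, and locally takes
finitely many values there. So $\dist(p_\alpha,p_\beta)$ is $G$-invariant
and locally bounded, and the claim follows from compactness.

Put $v=\sum\psi_\alpha v_\alpha$. By \eqref{eq:local} and the claim,
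$\abs{v_\alpha-v_\beta}\le C\sqrt t$ over the common supports. The forms
$d\psi_\alpha$ are bounded and add up to $0$, so $\abs{dv}\le C\sqrt t$.
Finally, by \eqref{eq:volume}, the integral of $t=e^\rho$ over
$\{j\le\rho\le j+1\}$ is bounded independently of $j$. This gives
\eqref{eq:initial}.
\end{proof}

\subsection{The harmonic map}
A weighted estimate, of the type introduced by Agmon, lets us replace $v$
by a harmonic map with the same energy growth.

\begin{prop}
\label{prop:harmonic}
There is a $G$-equivariant map $u=(u_k)_{k\in\OO}\colon\wX\to\CC$, with
harmonic coordinates, such that
\begin{equation}
\label{eq:energy}
\int_{\{\rho\le R\}}\abs{du}^2\le CR,\quad\text{for } R\ge1 .
\end{equation}
Moreover, $\sum_k\norm{u_k-\one_k(p)}_{C^2(K)}^2<\infty$ for each compact
set $K\subset\wX$.
\end{prop}

\begin{proof}
Let $\mathcal S_i$ be the space of sections that vanish almost everywhere
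outside $\{\rho\le i\}$. By Lemma~\ref{lem:poincare}, this is a Hilbert
space for the norm $\norm{ds}$. So there is a unique $s_i\in\mathcal S_i$
minimizing the integral of $\abs{dv+ds}^2$ over $\{\rho\le i+1\}$. The
nearest-point projection onto $\CC$ is equivariant and $1$-Lipschitz, and
it fixes the values of $v$. Composing $v+s_i$ with it does not increase
the energy. By uniqueness, $v+s_i$ takes values in $\CC$.

Let $\varphi=e^{-\epsilon\rho}$, with $0<\epsilon\le\epsilon_0=1/(8C_0L)$.
Lemma~\ref{lem:poincare}, applied to $\varphi s_i$, gives
$\norm{\varphi s_i}\le2C_0\norm{\varphi\,ds_i}$. Hence, the form
$\theta=2\,d\varphi\otimes s_i$ satisfies
$\norm{\theta}\le\frac12\norm{\varphi\,ds_i}$. The Euler--Lagrange
equation for $s_i$, tested against $\varphi^2s_i$, reads
\[
\int_X\langle\varphi\,dv+\varphi\,ds_i,\ \varphi\,ds_i+\theta\rangle=0 .
\]
Together with \eqref{eq:initial}, this yields
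\begin{equation}
\label{eq:weighted}
\norm{\varphi\,ds_i}\le3\norm{\varphi\,dv}\le C/\sqrt\epsilon,
\end{equation}
with $C$ independent of $i$ and $\epsilon$.

Thus, a subsequence of $(s_i)$ converges weakly in $W^{1,2}$, on each
relatively compact open set, to a section $s$. This section also satisfies
\eqref{eq:weighted}, for all $\epsilon\le\epsilon_0$. The map $u=v+s$ is
weakly harmonic. It takes values in $\CC$ almost everywhere, since $\CC$
is closed and convex. Taking $\epsilon=\epsilon_0/R$ gives
\eqref{eq:energy}.

By elliptic regularity, each $u_k$ is smooth, and the $C^2(K)$-norm of
$u_k-\one_k(p)$ is at most a fixed multiple of its $L^2$-norm on a
relatively compact neighborhood of $K$. This proves the last assertion. In
particular, $u$ is continuous, and takes values in $\CC$ everywhere.
\end{proof}

Equivariance means that $u_{gk}(gx)=u_k(x)$. Suppose $ak\subsetneq k$. The
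half-spaces $a^{-j}k$ are distinct, and $u(x)-\iota(p)$ is square-summable.
So $u_k(a^jx)-\one_k(a^jp)$ tends to $0$ as $\abs{j}\to\infty$. By
\eqref{eq:skewer},
\begin{equation}
\label{eq:limits}
\lim_{j\to+\infty}u_k(a^jx)=1,\qquad\lim_{j\to-\infty}u_k(a^jx)=0 .
\end{equation}
In view of (A2), none of the functions $u_k$ is constant.

\section{Isotropy and pencils}
\label{sect:pencils}

\subsection{Disjoint half-spaces}
Let $h\in\OO$, with stabilizer $H$. The function $u_h$ descends to the
complete K\"ahler manifold $X_h=H\backslash\wX$. The integral of
$\abs{du_h}^2$ over the part of $X_h$ above $\{\rho\le R\}$ equals the
integral of $\sum_{k\in Gh}\abs{du_k}^2$ over $\{\rho\le R\}$. Since
$\rho$ is Lipschitz, \eqref{eq:energy} shows that the energy of $u_h$ on
the ball of radius $R$ about a fixed point of $X_h$ is $O(R)$.

Let $\eta_R\colon X_h\to[0,1]$ be a $(1/R)$-Lipschitz function, equal to
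$1$ on that ball, and to $0$ outside the ball of radius $2R$. Then
$\eta_R$ has compact support, and
\begin{equation}
\label{eq:cutoff}
\lim_{R\to\infty}\int_{X_h}\abs{d\eta_R}^2\abs{du_h}^2=0 .
\end{equation}
Write $d^c=i(\bar\partial-\partial)$. The next lemma is a well-known
argument; see Li \cite{Li}.

\begin{lemma}
\label{lem:pluri}
Each $u_h$ is pluriharmonic. Thus, $\omega_h=\partial u_h$ is a nonzero,
closed, holomorphic $1$-form on $\wX$.
\end{lemma}

\begin{proof}
As $u_h$ is harmonic, the real $(1,1)$-form $\alpha=dd^cu_h$ is primitive.
So $\alpha^2\wedge\kappa^{n-2}=-c\abs{\alpha}^2\kappa^n$, for a constant
$c>0$. Stokes' theorem, applied to
$\eta_R^2\,d^cu_h\wedge\alpha\wedge\kappa^{n-2}$, and the Cauchy--Schwarz
inequality give
$\int\eta_R^2\abs{\alpha}^2\le C\int\abs{d\eta_R}^2\abs{du_h}^2$. By
\eqref{eq:cutoff}, $\alpha=0$.
\end{proof}

\begin{prop}
\label{prop:isotropy}
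We have $\omega_h\wedge\omega_k=0$, for all $h,k\in\OO$.
\end{prop}

\begin{proof}
Pointwise proportionality is an equivalence relation on nonzero
holomorphic $1$-forms, and $\omega_{k^*}=-\omega_k$. By (A3), it is enough
to treat the case when $h\cap k=\emptyset$.

By Lemma~\ref{lem:pluri}, the form
$T=du_h\wedge d^cu_h\wedge\kappa^{n-2}$ on $X_h$ is closed. For real
functions $f$ and $f'$, the top-degree form $df\wedge d^cf'\wedge T$ is,
at each point, a symmetric, positive semi-definite pairing of $df$ and
$df'$. Consider the $H$-invariant form
\[
\theta=\sum_{l\in Hk}u_l\,d^cu_l .
\]
By Proposition~\ref{prop:harmonic} and Lemma~\ref{lem:mult}, this sum
converges locally in $C^1$. Its derivative is
$d\theta=\sum_{l\in Hk}du_l\wedge d^cu_l$. By \eqref{eq:convex}, we have
$\sum_{l\in Hk}u_l^2\le\delta$.

Put $I_R=\int_{X_h}\eta_R^2\,d\theta\wedge T\ge0$. By Stokes' theorem and
the Cauchy--Schwarz inequality,
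\[
I_R=-2\int_{X_h}\eta_R\,d\eta_R\wedge\theta\wedge T
\le2\Big(\int_{X_h}d\eta_R\wedge d^c\eta_R\wedge T\Big)^{1/2}
(\delta I_R)^{1/2}.
\]
Hence $I_R\le C\int\abs{d\eta_R}^2\abs{du_h}^2$, which tends to $0$. So
$d\theta\wedge T=0$. All the summands of this form are nonnegative, and
therefore $du_k\wedge d^cu_k\wedge T=0$. The left side is a positive
multiple of $\abs{\omega_h\wedge\omega_k}^2\kappa^n$.
\end{proof}

\subsection{A first integral}
\label{subsec:integral}
Forms that are permuted by the monodromy give rise to symmetric
differentials. For finitely many forms, this device is familiar from
harmonic maps to buildings; see for instance \cite{Kl}. Here we apply it
to a square-summable family.

\begin{lemma}
\label{lem:integral}
There is a non-constant meromorphic function $F$ on $\oX$ whose lift to
$\wX$ satisfies $dF\wedge\omega_k=0$, for all $k\in\OO$.
\end{lemma}

\begin{proof}
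For $m\ge2$, the sum $q_m=\sum_{k\in\OO}\omega_k^m$ converges locally
uniformly, and is $G$-invariant. It defines a holomorphic section of
$\operatorname{Sym}^m\Omega^1_X$.

We claim that $q_m$ is meromorphic on $\oX$. In a chart $U$, let $E$ be
the sum of the squared Euclidean norms of the forms $\omega_k$. This is a
plurisubharmonic function on $U\setminus D$. By \eqref{eq:energy}, the
function $\abs{du}^2/t$ is integrable on $X$. Comparing \eqref{eq:metric}
with the Euclidean metric, we see that $E\,\abs{z_1\cdots z_r}^N$ is
Lebesgue integrable, for some $N$. Apply the sub-mean value inequality on
the polydisc about $z$ with radii $\abs{z_j}/2$ for $j\le r$, and with
fixed radii for $j>r$. We get $E\le C\abs{z_1\cdots z_r}^{-N-2}$ near the
center of $U$. Since $\abs{q_m}\le CE^{m/2}$, the claim follows.

Fix $h\in\OO$. By Proposition~\ref{prop:isotropy}, on the connected open
set $\{\omega_h\ne0\}$ we may write $\omega_k=\phi_k\omega_h$, with
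$\phi_k$ holomorphic. The forms are closed, so $d\phi_k\wedge\omega_h=0$.
We have $q_m=P_m\omega_h^m$, where $P_m=\sum_k\phi_k^m$. At each point, the
numbers $P_m$ determine the set of nonzero values of the $\phi_k$. Indeed,
these values are the inverses of the poles of the meromorphic function
\[
\zeta\longmapsto\sum_k\frac{\phi_k^2}{1-\zeta\phi_k},
\]
whose Taylor series at $0$ is $\sum_{m\ge2}P_m\zeta^{m-2}$. Since
$\phi_h=1$, some $P_e$ is not identically zero. The ratios
\[
F_m=q_m^e/q_e^m=P_m^e/P_e^m
\]
are meromorphic functions on $\oX$, and $dF_m\wedge\omega_k=0$ for all
$k$. It remains to show that one of them is non-constant.

Suppose not. On a small ball, write $P_e=\psi^e$, with $\psi$ holomorphic
and nowhere zero. All the functions $P_m/\psi^m$ are constant there. By
the above, the continuous functions $\phi_k/\psi$ take their values in a
fixed countable set, and so they are constant. Taking $k=h$ shows that
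$\psi$ is constant. Hence every $\phi_k$ is constant, on the ball and thus
everywhere. Now pick $a\in G$ with $ah\subsetneq h$. Then
$\omega_{ah}=c\,\omega_h$ for some $c\in\C^*$, and equivariance gives
$\omega_{a^jh}=c^j\omega_h$ for all $j\in\Z$. This contradicts the
convergence of $\sum_k\abs{\omega_k}^2$.
\end{proof}

\begin{prop}
\label{prop:pencil}
Some finite-index subgroup of $G$ has a pencil whose kernel contains no
element that skewers a member of $\OO$.
\end{prop}

\begin{proof}
Blow up $\oX$ along smooth centers, so that $F$ becomes a holomorphic map
to $\CP^1$ and the preimage of $D$ has normal crossings. The preimage $X'$
of $X$ still has fundamental group $G$. Stein factorization yields a
holomorphic map $f$ from $X'$ to a compact curve, with connected general
fiber. Over the complement $\Sigma$ of a suitable finite set, $f$ is a
locally trivial fibration, and $F$ is finite with $dF\ne0$.

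We recall the standard description of $G$ in this situation. Let $N$ be
the image in $G$ of the fundamental group of a fiber over $\Sigma$. The
map $\pi_1(f^{-1}(\Sigma))\to G$ is onto, so $N$ is a finitely generated
normal subgroup. The kernel of this map is normally generated by the
meridians of the components of the removed fibers. Under $f$, those
meridians go to powers of loops around the punctures of $\Sigma$. Thus
$G/N$ is the fundamental group of an orientable $2$-orbifold of finite
type, and it contains a curve group of finite index. The preimage of that
curve group in $G$ has a pencil with kernel $N$.

Pull the functions $u_k$ back to the universal cover of $X'$. By
Lemma~\ref{lem:integral}, they are constant on each component of the
preimage of a fiber over $\Sigma$. These components are $N$-invariant, and
their union is dense. So each $u_k$ is $N$-invariant. By
\eqref{eq:limits}, no element of $N$ skewers $k$.
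\end{proof}

\subsection{The factorization theorem}
A finite-index subgroup of a quasi-K\"ahler group is again quasi-K\"ahler:
extend the finite cover of $X$ to a branched cover of $\oX$, and resolve
the singularities. Note also that a pencil, restricted to a finite-index
subgroup, is a pencil onto its image.

\begin{theorem}
\label{thm:main}
Let $G$ be a quasi-K\"ahler group, acting on a finite-dimensional CAT(0)
cube complex. Then there exist a finite-index subgroup $G_0$ and pencils
$f_i\colon G_0\to\Lambda_i$, $1\le i\le r$, such that every element in the
kernel of
\[
\Phi=(\ab,f_1,\dots,f_r)\colon G_0\longrightarrow
\Z^b\times\Lambda_1\times\cdots\times\Lambda_r
\]
is elliptic.
\end{theorem}

\begin{proof}
Consider in turn the finitely many orbits $Gh$ of skewered half-spaces. If
$h$ or $h^*$ is narrow, apply Lemma~\ref{lem:narrow}. Otherwise, split
$Gh\cup Gh^*$ as in Lemma~\ref{lem:wide}, and apply
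Proposition~\ref{prop:pencil} to each part and to the finite-index
subgroup for which it is admissible. Let $G_0$ be the intersection of all
the subgroups so obtained, and let $f_1,\dots,f_r$ be the restrictions to
$G_0$ of all the pencils.

An element $g\in\ker\Phi$ has a nonzero power in
$G_0'\cap\bigcap_i\ker f_i$. By construction, this power skewers no
half-space. It is elliptic by (C3), and hence so is $g$.
\end{proof}

\section{Subgroups of right-angled Artin groups}
\label{sect:subgroups}

\subsection{Proper actions}
We can now answer the first question from the Introduction.

\begin{theorem}
\label{thm:equiv}
For a virtually torsion-free quasi-K\"ahler group $G$, the following are
equivalent.
\begin{enumerate}
\item\label{e1} $G$ acts properly on a finite-dimensional CAT(0) cube
complex.
\item\label{e2} A finite-index subgroup of $G$ embeds in a right-angled
Artin group.
\item\label{e3} A finite-index subgroup of $G$ embeds in a finite product
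of curve groups.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume \eqref{e1}. In Theorem~\ref{thm:main}, we may take $G_0$
torsion-free. Then $\Phi$ is injective, which gives \eqref{e3}. Curve
groups embed in right-angled Artin groups \cite{CW}, and the latter class
is closed under products. So \eqref{e3} implies \eqref{e2}. Finally, if a
subgroup of index $j$ acts freely on $Y$, then the induced action of $G$
on $Y^j$ is proper. So \eqref{e2} implies \eqref{e1}.
\end{proof}

The next corollary is due to Delzant and Py \cite{DP} when $D=\emptyset$.

\begin{corollary}
\label{cor:compact}
If the fundamental group of a compact, nonpositively curved cube complex
is quasi-K\"ahler, then it is virtually a product of curve groups.
\end{corollary}

\begin{proof}
The group is torsion-free and of type $\mathrm{FP}_\infty$. By
\cite{BHMS}, a subgroup of type $\mathrm{FP}_\infty$ in a finite product
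of curve groups is virtually such a product.
\end{proof}

\subsection{Fixed points}
The graph consisting of an edge and an isolated vertex is the smallest one
that is not complete multipartite. Its right-angled Artin group,
$\Z^2*\Z$, gives an obstruction that is easy to check.

\begin{prop}
\label{prop:obstruction}
Let $G$ be a quasi-K\"ahler group containing a subgroup $M\cong\Z^2*\Z$.
In every action of $G$ on a finite-dimensional CAT(0) cube complex, some
nontrivial element of $M$ is elliptic.
\end{prop}

\begin{proof}
Take $G_0$ and $\Phi$ as in Theorem~\ref{thm:main}. Replacing the three
generators of $M$ by powers, we may assume $M\subset G_0$. A curve group
that contains $\Z^2$ is abelian. So none of the maps $\ab,f_1,\dots,f_r$
is injective on $M$.

Any two nontrivial normal subgroups of $M$ intersect nontrivially.
Otherwise they would commute, and so they would be abelian, since
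centralizers of nontrivial elements of $M$ are abelian. But $M$ has no
nontrivial abelian normal subgroup. It follows that $M\cap\ker\Phi\ne1$.
\end{proof}

\begin{corollary}
\label{cor:fixed}
A quasi-K\"ahler group acts without a global fixed point on some
finite-dimensional CAT(0) cube complex if and only if one of its
finite-index subgroups maps onto $\Z$.
\end{corollary}

\begin{proof}
An epimorphism from a subgroup of index $j$ onto $\Z$ induces a cubical
action on $\R^j$ with unbounded orbits. If there is no such epimorphism,
then the target of $\Phi$ is trivial, and so every element is elliptic. A
finitely generated group of elliptic automorphisms of a finite-dimensional
CAT(0) cube complex has a global fixed point; see \cite{Sa} and \cite{LV}.
\end{proof}

\section{Braid groups and Artin groups}
\label{sect:artin}

\subsection{Spherical and affine types}
\label{subsec:types}
Let $(m_{st})$ be a Coxeter matrix on a finite set. The {\em Artin group}
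$A$ is generated by this set, with a relation $sts\cdots=tst\cdots$
between words of length $m_{st}$, for each pair $s\ne t$ with
$m_{st}<\infty$. Setting $s^2=1$ for all $s$ gives the Coxeter group $W$.
The group $A$ is the direct product of its irreducible factors, one for
each component of the Coxeter diagram. An irreducible Artin group is
{\em spherical} if $W$ is finite, {\em affine} if $W$ is an affine Weyl
group, and {\em free} if $m_{st}=\infty$ for all $s\ne t$.

Groups of these three types are quasi-projective. In the spherical case,
$A$ is the fundamental group of the regular orbit space of the
complexified reflection representation of $W$ \cite{Br}. The same is true
in the affine case \cite{Ng}. There, the regular orbit space is the
quotient of a Zariski open subset of an algebraic torus by a free action
of the finite Weyl group. Free groups are fundamental groups of punctured
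lines.

\begin{theorem}
\label{thm:braid}
Let $A$ be an Artin group with three standard generators whose labels
$m_{st}$ form one of the triples
\[
(2,3,3),\quad(2,3,4),\quad(2,3,5),\quad(2,3,6),\quad(2,4,4),\quad(3,3,3).
\]
Whenever a finite-index subgroup of $A$ acts on a finite-dimensional
CAT(0) cube complex, some element of infinite order is elliptic. In
particular, no such action is proper, and $A$ is not virtually special.

This applies to the braid groups $B_n$ with $n\ge4$, and to all
irreducible spherical or affine Artin groups of rank at least $3$.
\end{theorem}

\begin{proof}
By \cite{vdL}, the three generators span the Artin group of rank $3$ with
the given labels. So we may assume $A$ has rank $3$. It is then spherical
or affine, and hence quasi-projective. By
Proposition~\ref{prop:obstruction}, it is enough to find $\Z^2*\Z$ inside
$A$, since every finite-index subgroup will then contain a copy as well.

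Crisp and Paris \cite{CP} proved that the squares of the standard
generators generate the right-angled Artin group whose edges are the pairs
with $m_{st}=2$. For the first five triples, this group is $\Z^2*\Z$.

Now let $A$ have labels $(3,3,3)$. By \cite{KP}, the Artin group with
labels $(2,3,4)$ is isomorphic to $A\rtimes\Z$, where $\Z$ permutes the
three generators cyclically. Its index $3$ subgroup $A\times\Z$ contains a
copy of $\Z^2*\Z$. Having trivial center, this copy projects injectively
to $A$.

For the last assertion, note that a connected spherical or affine diagram
with at least three vertices has a connected subdiagram on three vertices.
That subdiagram is spherical or affine, so it is one of the six listed.
\end{proof}

The bound $n\ge4$ is sharp, since $B_3$ contains $F_2\times\Z$ with finite
index.

\subsection{Quasi-projective Artin groups}
We turn to the second question from the Introduction. This time, the
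cubical action comes from the Coxeter group.

\begin{theorem}
\label{thm:serre}
For an Artin group $A$, the following are equivalent.
\begin{enumerate}
\item\label{s1} $A$ is quasi-projective.
\item\label{s2} $A$ has a quasi-K\"ahler subgroup of finite index.
\item\label{s3} Each irreducible factor of $A$ is spherical, affine, or
free.
\end{enumerate}
\end{theorem}

\begin{proof}
By \S\ref{subsec:types}, condition \eqref{s3} implies \eqref{s1}, which in
turn implies \eqref{s2}. Suppose $G\subset A$ is quasi-K\"ahler of finite
index, and some irreducible factor $A_1$ is of none of the three types.
Let $W$ be the Coxeter group of $A_1$, and let $\pi\colon A\to W$ be the
projection. The group $W$ is irreducible, infinite, and not affine. We
need three facts about it.
\begin{enumerate}
\item[(a)] $W$ acts properly on a finite-dimensional CAT(0) cube complex
\cite{NR}.
\item[(b)] Finite-index subgroups of $W$ have trivial center \cite{Qi}.
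Thus, every reflection has an infinite conjugacy class.
\item[(c)] In a torsion-free subgroup of finite index in $W$, no two
nontrivial normal subgroups commute.
\end{enumerate}
To see (c), recall that $W$ contains a rank one isometry of its Davis
complex \cite{CF}. So $W$ and its finite-index subgroups are
acylindrically hyperbolic \cite{Os}. An infinite normal subgroup of such a
group contains two independent loxodromic elements \cite[\S7]{Os}, and
therefore has finite centralizer.

Apply Theorem~\ref{thm:main} to the action of $G$ given by $\pi$ and (a).
Shrinking $G_0$, we may assume $W_0=\pi(G_0)$ is torsion-free. Then $\pi$
kills $\ker\Phi$. Put $N_i=\ker f_i$, and define $K_0=G_0'$ and
$K_i=[K_{i-1},N_i]$. We have $\pi(K_0)=W_0'\ne1$. On the other hand,
$K_r\subset\ker\Phi$, so $\pi(K_r)=1$. By (c), there is an index $i$ with
$\pi(N_i)=1$. The curve group $\Lambda_i$ then maps onto $W_0$, so it is
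not abelian.

Let $\mathcal R$ be the set of reflections in $W$, and let $\Z[\mathcal
R]$ be the free abelian group with basis $\{e_x\}_{x\in\mathcal R}$,
permuted by conjugation. Following Tits \cite{Ti}, define a homomorphism
\[
\tau\colon A\longrightarrow A_1\longrightarrow\Z[\mathcal R]\rtimes W,
\qquad s\longmapsto(e_s,s).
\]
It is well defined, because both sides of the relation for $s$ and $t$
have first coordinate $e_{st}$, the sum of the $e_x$ over the $m_{st}$
reflections $x$ in the dihedral group $\langle s,t\rangle\subset W$.

The group $\tau(N_i)$ is a finitely generated, $W_0$-invariant subgroup of
$\Z[\mathcal R]$. The supports of its elements form a finite,
$W_0$-invariant set of reflections. By (b), this set is empty. Hence the
restriction of $\tau$ to $G_0$ factors through $\Lambda_i$.

Since $A_1$ is not free, it has generators $s\ne t$ with
$m=m_{st}<\infty$. The elements $s^2$ and $(st)^m$ commute. Their images
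under $\tau$ are $2e_s$ and $2e_{st}$, which are linearly independent.
Suitable powers of these two elements lie in $G_0$, and their images
generate a copy of $\Z^2$ in $\Lambda_i$. This is impossible in a
non-abelian curve group.
\end{proof}

\section{Examples}
\label{sect:examples}

We end with two further applications, followed by two examples that show
the limits of the statements and of the estimates.

\begin{example}
The Artin group of rank $3$ with finite labels $(a,b,c)$ is
quasi-projective if and only if $1/a+1/b+1/c\ge1$, by
Theorem~\ref{thm:serre}. The groups with labels $(2,3,5)$ and $(2,3,7)$
both have abelianization $\Z$. So they have the same lower central series
quotients, Chen groups, and first resonance variety, which are the
invariants studied in \cite{PS}. Only the first of them is quasi-K\"ahler.
\end{example}

\begin{example}
Let $\operatorname{Mod}_{g,n}$ be the mapping class group of a surface of
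genus $g$ with $n$ punctures, where $3g-3+n\ge2$. It has a
quasi-projective subgroup of finite index, coming from a moduli space with
level structure, and it contains $\Z^2*\Z$ by \cite{Ko}. By
Proposition~\ref{prop:obstruction}, it has no proper action on a
finite-dimensional CAT(0) cube complex. For $g\ge3$ this follows from work
of Kapovich and Leeb \cite{KL}; the argument here applies in every genus.
Moreover, by Corollary~\ref{cor:fixed}, the group
$\operatorname{Mod}_{g,n}$ has a global fixed point in every such complex
precisely when all its finite-index subgroups have finite abelianization.
\end{example}

\begin{example}
Let $N$ be the kernel of the homomorphism $F_2\times F_2\times F_2\to\Z$
that sends each generator to $1$. This is Stallings' group, which is not
of type $\mathrm{FP}_3$. It is quasi-projective, by \cite{DPS2}. So the
embedding in Theorem~\ref{thm:equiv}\eqref{e3} cannot be improved to an
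isomorphism, and compactness is needed in Corollary~\ref{cor:compact}.
\end{example}

\begin{example}
Let $X=\C\setminus\{0,1\}$, so that $\wX$ is the upper half-plane, and let
$Y$ be the tree dual to the Farey tessellation. Let $h$ be the half-space
to the right of the imaginary axis. Its stabilizer is trivial, and it is
skewered by the translation $w\mapsto w+2$, which represents a loop around
a puncture. By \eqref{eq:limits}, the function $u_h$ tends to $0$ and to
$1$ at the two ends of the line $y=1$. Integrating over large semicircles
in $\{y\ge1\}$ shows that $u_h$ has infinite energy. Thus, the right side
of \eqref{eq:energy} cannot be replaced by a constant, even for a free
group acting on a tree.
\end{example}

\begin{thebibliography}{99}

\bibitem{BC} R.~Blasco-Garc\'{\i}a, J.~I.~Cogolludo-Agust\'{\i}n,
{\em Quasi-projectivity of even Artin groups}, Geom. Topol. \textbf{22}
(2018), 3979--4011.

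\bibitem{BHMS} M.~Bridson, J.~Howie, C.~F.~Miller III, H.~Short,
{\em The subgroups of direct products of surface groups}, Geom. Dedicata
\textbf{92} (2002), 95--103.

\bibitem{Br} E.~Brieskorn, {\em Die Fundamentalgruppe des Raumes der
regul\"aren Orbits einer endlichen komplexen Spiegelungsgruppe}, Invent.
Math. \textbf{12} (1971), 57--61.

\bibitem{CF} P.-E.~Caprace, K.~Fujiwara, {\em Rank-one isometries of
buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal.
\textbf{19} (2010), 1296--1319.

\bibitem{CaS} P.-E.~Caprace, M.~Sageev, {\em Rank rigidity for CAT(0) cube
complexes}, Geom. Funct. Anal. \textbf{21} (2011), 851--891.

\bibitem{CFI} I.~Chatterji, T.~Fern\'os, A.~Iozzi, {\em The median class
and superrigidity of actions on CAT(0) cube complexes}, with an appendix
by P.-E.~Caprace, J. Topol. \textbf{9} (2016), 349--400.

\bibitem{CoS} K.~Corlette, C.~Simpson, {\em On the classification of
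rank-two representations of quasiprojective fundamental groups}, Compos.
Math. \textbf{144} (2008), 1271--1331.

\bibitem{CP} J.~Crisp, L.~Paris, {\em The solution to a conjecture of Tits
on the subgroup generated by the squares of the generators of an Artin
group}, Invent. Math. \textbf{145} (2001), 19--36.

\bibitem{CW} J.~Crisp, B.~Wiest, {\em Embeddings of graph braid and
surface groups in right-angled Artin groups and braid groups}, Algebr.
Geom. Topol. \textbf{4} (2004), 439--472.

\bibitem{DG} T.~Delzant, M.~Gromov, {\em Cuts in K\"ahler groups}, in:
Infinite groups: geometric, combinatorial and dynamical aspects, Progr.
Math. \textbf{248}, Birkh\"auser, 2005, 31--55.

\bibitem{DP} T.~Delzant, P.~Py, {\em Cubulable K\"ahler groups}, Geom.
Topol. \textbf{23} (2019), 2125--2164.

\bibitem{DPS2} A.~Dimca, S.~Papadima, A.~Suciu, {\em Quasi-K\"ahler
Bestvina--Brady groups}, J. Algebraic Geom. \textbf{17} (2008), 185--197.

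\bibitem{DPS} A.~Dimca, S.~Papadima, A.~Suciu, {\em Topology and geometry
of cohomology jump loci}, Duke Math. J. \textbf{148} (2009), 405--457.

\bibitem{GS} M.~Gromov, R.~Schoen, {\em Harmonic maps into singular spaces
and $p$-adic superrigidity for lattices in groups of rank one}, Publ.
Math. IH\'ES \textbf{76} (1992), 165--246.

\bibitem{Ha} T.~Haettel, {\em Virtually cocompactly cubulated Artin--Tits
groups}, Int. Math. Res. Not. (2021), 2919--2961.

\bibitem{HW1} F.~Haglund, D.~Wise, {\em Special cube complexes}, Geom.
Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{HW2} F.~Haglund, D.~Wise, {\em Coxeter groups are virtually
special}, Adv. Math. \textbf{224} (2010), 1890--1903.

\bibitem{HJP} J.~Huang, K.~Jankiewicz, P.~Przytycki, {\em Cocompactly
cubulated $2$-dimensional Artin groups}, Comment. Math. Helv. \textbf{91}
(2016), 519--542.

\bibitem{KL} M.~Kapovich, B.~Leeb, {\em Actions of discrete groups on
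nonpositively curved spaces}, Math. Ann. \textbf{306} (1996), 341--352.

\bibitem{KM} M.~Kapovich, J.~Millson, {\em On representation varieties of
Artin groups, projective arrangements and the fundamental groups of smooth
complex algebraic varieties}, Publ. Math. IH\'ES \textbf{88} (1998),
5--95.

\bibitem{KP} R.~P.~Kent IV, D.~Peifer, {\em A geometric and algebraic
description of annular braid groups}, Internat. J. Algebra Comput.
\textbf{12} (2002), 85--97.

\bibitem{Kl} B.~Klingler, {\em Symmetric differentials, K\"ahler groups
and ball quotients}, Invent. Math. \textbf{192} (2013), 257--286.

\bibitem{Ko} T.~Koberda, {\em Right-angled Artin groups and a generalized
isomorphism problem for finitely generated subgroups of mapping class
groups}, Geom. Funct. Anal. \textbf{22} (2012), 1541--1590.

\bibitem{LV} N.~Leder, O.~Varghese, {\em A note on locally elliptic
actions on cube complexes}, Innov. Incidence Geom. \textbf{18} (2020),
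1--6.

\bibitem{vdL} H.~van der Lek, {\em The homotopy type of complex hyperplane
complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem{Li} P.~Li, {\em On the structure of complete K\"ahler manifolds
with nonnegative curvature near infinity}, Invent. Math. \textbf{99}
(1990), 579--600.

\bibitem{Ng} Nguyen Viet Dung, {\em The fundamental groups of the spaces
of regular orbits of the affine Weyl groups}, Topology \textbf{22} (1983),
425--435.

\bibitem{NR} G.~Niblo, L.~Reeves, {\em Coxeter groups act on CAT(0) cube
complexes}, J. Group Theory \textbf{6} (2003), 399--413.

\bibitem{Os} D.~Osin, {\em Acylindrically hyperbolic groups}, Trans. Amer.
Math. Soc. \textbf{368} (2016), 851--888.

\bibitem{PS} S.~Papadima, A.~Suciu, {\em Algebraic invariants for
right-angled Artin groups}, Math. Ann. \textbf{334} (2006), 533--555.

\bibitem{Py} P.~Py, {\em Coxeter groups and K\"ahler groups}, Math. Proc.
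Cambridge Philos. Soc. \textbf{155} (2013), 557--566.

\bibitem{Qi} D.~Qi, {\em On irreducible, infinite, nonaffine Coxeter
groups}, Fund. Math. \textbf{193} (2007), 79--93.

\bibitem{Sa} M.~Sageev, {\em Ends of group pairs and non-positively curved
cube complexes}, Proc. London Math. Soc. \textbf{71} (1995), 585--617.

\bibitem{Ti} J.~Tits, {\em Normalisateurs de tores. I. Groupes de Coxeter
\'etendus}, J. Algebra \textbf{4} (1966), 96--116.

\bibitem{Wi} D.~Wise, {\em The cubical route to understanding groups},
Proceedings of the International Congress of Mathematicians (Seoul, 2014),
Vol.~II, 1075--1099.

\bibitem{Zu} S.~Zucker, {\em Hodge theory with degenerating coefficients:
$L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109}
(1979), 415--476.

\end{thebibliography}

\end{document}
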